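\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theoremmain}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\ZZ{\mathbb{Z}}
\def\NN{\mathbb{N}}
\def\QQ{\mathbb{Q}}
\def\CC{\mathbb{C}}
\def\FF{\mathbb{F}}
\def\OO{\mathcal{O}}
\def\WW{\mathcal{W}}
\def\cZ{\mathcal{Z}}
\def\mm{\mathfrak{m}}
\def\BU{\mathbf{U}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The eigenvalues of $U$ away from the integer weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{eigencurve, overconvergent modular forms, $p$-adic interpolation}
\subjclass[2020]{11F85 (primary), 11F33 (secondary)}

\begin{document}

\begin{abstract}
Roe \cite{roe} found the valuations of the eigenvalues of $U$ on the $3$-adic eigencurve over the annulus $1/3<|w|<1$. We show that the $n$th eigenvalue itself is $(-w^2)^n$ times a locally analytic function of $w$ and $n$. We prove the corresponding result for every prime and tame level on the complement of the closure of the integer weights, a region which cannot be enlarged.
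\end{abstract}

\maketitle

\section{Introduction}

This paper strengthens the main theorem of Roe \cite{roe} by passing from the slopes of $U$ to its eigenvalues. It then extends the stronger statement to all primes, all tame levels and the largest possible region of weight space.

Take $p=3$ and tame level $1$, and use the coordinate $w=\kappa(4)-1$ on even weights. Roe proved that over $1/3<|w|<1$ the eigencurve of Coleman and Mazur \cite{cm} consists of one annulus for each $n\ge0$, on which the slope is $2n\,v(w)$.\footnote{Here $v(3)=1$. The arXiv version of \cite{roe} prints $n\,v(w)$, but its proof, in which $d^3=w_0^2$, gives $2n\,v(w)$. We rederive the slopes in Section \ref{sec-three}.} We show that these annuli are the fibres at $n=0,1,2,\dots$ of a single family, in which $n$ is a $3$-adic analytic variable. Let $R=\ZZ_3[[w,3/w]]$ be the ring of analytic functions on the annulus that are defined over $\QQ_3$ and bounded by $1$. Its maximal ideal is $\mm=(w,3/w)$.

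\begin{theoremmain}\label{thm-three}
There are elements $c_m\in\mm^{\lceil m/3\rceil}$, with $c_0=1$, such that for $1/3<|w|<1$ the nonzero eigenvalues of $U$ on overconvergent modular forms of weight $\kappa$ are
\[
\lambda_n=(-w^2)^n\sum_{m\ge0}c_m\binom nm,\qquad n=0,1,2,\dots,
\]
each with multiplicity $1$. Moreover
\[
\frac{\lambda_n}{(-w^2)^n}\equiv1+\binom n2\Big(\frac3w-w\Big)\pmod{\mm^2}.
\]
For each prime $\ell\ne3$ there are $c_{\ell,m}\in\mm^{\lceil m/3\rceil}$ such that $T_\ell$ acts on the $n$th eigenform by $\ell^n\sum_m c_{\ell,m}\binom nm$.
\end{theoremmain}

Every sequence has an expansion in binomial coefficients, so the content lies in the decay of $c_m$. It makes the sums converge for all $n\in\ZZ_3$, and by Amice's theorem \cite{amice} it makes them locally analytic. Linear growth of the exponent is the true order (Lemma \ref{sharp-lemma}), although we do not claim that the constant $1/3$ is best possible.

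Now let $p$ be any prime, and take tame level $\Gamma_1(N)$ with $p\nmid N$. Put $L=p$ if $p$ is odd and $L=4$ if $p=2$. Fix a component $\WW$ of weight space, with coordinate $w=\kappa(1+L)-1$. Write $w_k$ for the coordinate of the integer weight $x^k$, and $\cZ$ for the closure of the integer weights. Choose an integer $r\ge0$, with $r\ge1$ if $p=2$. Let $K$ be the set of integers $0\le k<(p-1)p^r$ with $x^k\in\WW$, and set
\[
\Omega=\{\kappa\in\WW: v(w-w_k)<v(Lp^r)\text{ for all }k\in K\},\qquad
\varpi=\prod_{k\in K}(w-w_k)^{p-1}.
\]
As $r$ grows, the regions $\Omega$ exhaust $\WW\setminus\cZ$. Roe's annulus is the case $p=3$, $r=0$, where $\varpi=w^2$. For $\kappa\in\Omega$ and $n\ge0$, let $M_n(\kappa)$ be the sum of the generalized eigenspaces of $U$ in weight $\kappa$ whose eigenvalues satisfy
\[
n\,v(\varpi(\kappa))<v(\lambda)\le(n+1)\,v(\varpi(\kappa)).
\]

\begin{theoremmain}\label{thm-general} $ $
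\begin{enumerate}
\item The spaces $M_n(\kappa)$ form a vector bundle $M_n$ on $\Omega$, whose rank depends only on $n$ modulo $p-1$.
\item Let $T$ be a product of diamond operators and operators $T_\ell$ with $\ell\ne p$, and let $a,i\ge0$ be integers. There are analytic functions $c_m$ on $\Omega$ such that, for $\nu\ge0$ and $n=a+(p-1)\nu$,
\[
\tr\big(T\,(U/\varpi^n)^i\mid M_n\big)=\sum_{m\ge0}c_m\binom\nu m .
\]
For each affinoid $Y\subset\Omega$ there is a $\rho<1$, independent of $N$, $T$, $a$ and $i$, such that $|c_m|\le\rho^m$ on $Y$ for all $m$.
\item Let $\kappa\in\cZ$, and suppose that $\kappa$ is even if $N\le2$. On no neighbourhood of $\kappa$ can the finite slope forms be divided according to slope into pieces of bounded dimension.
\end{enumerate}
\end{theoremmain}

By Newton's identities, the characteristic polynomials of $U/\varpi^n$ and of the $T_\ell$ on $M_n$ therefore extend to locally analytic functions of $(\kappa,\nu)\in\Omega\times\ZZ_p$. The Newton polygon of the first is locally constant in $\nu$, which accounts for the arithmetic progressions seen among slopes.

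In Section \ref{sec-prelim} we list the facts that we quote, and prove that a bounded function on $\Omega$ which is small at certain classical weights is small everywhere.

Section \ref{sec-model} realizes the eigenvalues of $U$ in a space of functions on $\ZZ_p$, and estimates the resulting matrix on the discs removed from $\WW$. In Section \ref{sec-char} we carry that estimate to $\Omega$ and show that it is attained. This produces the bundles $M_n$.

Section \ref{sec-interp} contains the main idea. The theta operator arranges the traces at classical weights into a symmetric function of two integers. This function is analytic in one variable, hence in the other, and hence jointly. Theorem \ref{thm-general} follows.

In Section \ref{sec-three} we make the argument explicit for $p=3$ and prove Theorem \ref{thm-three}. Section \ref{sec-other} compares our results with the literature.

\subsection*{Acknowledgements}
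Showing that a lower bound for a Newton polygon is attained, by using Atkin--Lehner symmetry at a classical weight, is the method of Liu, Wan and Xiao \cite{lwx}. Diao and Yao \cite{dy} carried it to modular curves using modular symbols. The symmetry in Section \ref{sec-interp} is a form of the one behind the infinite fern of Gouv\^ea and Mazur \cite{gm}, and such symmetries were applied to slopes in \cite{lwx} and \cite{bp-fredholm}. Lemma \ref{cross-lemma} is a $p$-adic analogue of the theorem of Bernstein and Siciak on separately analytic functions \cite{siciak}. The ring in Lemma \ref{hodge-lemma} is modelled on Berthelot's divided powers of level $r$.

\section{Preliminaries}\label{sec-prelim}

We normalize $v(p)=1$ and $|p|=1/p$. We write $\OO$ for the ring of integers of $\CC_p$, $\NN$ for the non-negative integers, $|f|_Y$ for the supremum norm on $Y$, and $\Delta$ for the forward difference operator. Put
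\[
\sigma=\#K,\qquad Q=L\sigma=p^{r+1}.
\]
For $k\in K$ let $B_k$ be the closed disc $v(w-w_k)\ge v(Lp^r)$. Since $v(w_k-w_{k'})=v(L)+v(k-k')$, these discs are disjoint. Counting the elements of $K$ congruent to $k$ modulo $p,\dots,p^r$ gives
\begin{equation}\label{gauss-eq}
\min_{B_k}v(\varpi)=(p-1)\sigma v(L)+p^r-1=Q-1.
\end{equation}

Fix a character $\chi$ of conductor $pL$ with $x\chi\in\WW$. For $s\in\CC_p$ with $v(s)>-1/2$, define the weight
\[
\kappa_s(x)=x\,\chi(x)\exp(\sigma s\log x).
\]
Then $v(w(\kappa_s)-w_k)=1/(p-1)$ for all $k\in K$. Hence $\kappa_s\in\Omega$ and $v(\varpi(\kappa_s))=\sigma$. The same holds, on its own component, for every weight $x^k\psi$ with $k\in\ZZ$ and $\psi$ of conductor $pL$. For $s\in\ZZ$ we have $\kappa_s=x^{1+\sigma s}\chi_s$ with $\chi_s$ of conductor $pL$, and $\chi_s=\chi_{-s}$ whenever $p-1$ divides $2s$.

Let $M^\dagger_\kappa\supset S^\dagger_\kappa$ be the spaces of overconvergent forms and cusp forms. For a character $\psi$ modulo $p^j$ with $j\ge1$, let $M^{\mathrm{cl}}_k(\psi)\supset S^{\mathrm{cl}}_k(\psi)$ be the classical spaces of level $\Gamma_1(N)\cap\Gamma_0(p^j)$. We use the following standard facts.

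\begin{enumerate}
\item[(A)] The characteristic power series $P_M(\kappa,X)$ and $P_S(\kappa,X)$ of $U$ on $M^\dagger_\kappa$ and $S^\dagger_\kappa$ have coefficients in $\ZZ_p[[w]]$, and all Hecke eigenvalues lie in $\OO$. The curve $P_M=0$ is flat over $\WW$. Over an affinoid $Y\subset\WW$, an open and closed piece of it that is finite over $Y$ determines a Hecke-stable vector bundle on $Y$. The fibres of this bundle are the corresponding sums of generalized eigenspaces \cite{col-banach,cm,buzzard}.
\item[(B)] For $k\ge2$, the space $M^{\mathrm{cl}}_k(\psi)$ lies in $M^\dagger_{x^k\psi}$ and contains all generalized eigenforms of slope less than $k-1$. The same holds for cusp forms \cite{col-classical,col-higher}.
\item[(C)] For $h\ge1$, the operator $\theta^h=(q\,d/dq)^h$ maps $M^\dagger_{x^{1-h}\psi}$ to $M^\dagger_{x^{1+h}\psi}$ and commutes with the diamond operators \cite{col-classical,col-higher}. From $q$-expansions, $U\theta^h=p^h\theta^hU$ and $T_\ell\theta^h=\ell^h\theta^hT_\ell$, and $\theta^h$ is injective on forms of positive slope.
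\item[(D)] Let $\psi$ be primitive and $k\ge2$. Then $\lambda\mapsto p^{k-1}/\lambda$ matches the eigenvalues of $U$ on $S^{\mathrm{cl}}_k(\psi)$ with those on $S^{\mathrm{cl}}_k(\psi^{-1})$. On the Eisenstein subspace, half of the slopes are $0$ and half are $k-1$ \cite[Thm.~4.6.17 and \S4.7]{miyake}.
\end{enumerate}

We also need three statements about functions on $\Omega$. The first is a Harnack inequality.

\begin{lemma}\label{harnack-lemma}
Let $D\subset\Omega$ be a closed disc and $Y\subset\Omega$ an affinoid subdomain. There is a $c>0$ such that $|f|_Y\le|f|_D^{\,c}$ for every analytic $f$ on $\Omega$ bounded by $1$. In particular, such an $f$ has $|f|=1$ everywhere or $|f|<1$ everywhere.
\end{lemma}
\begin{proof}
In the Berkovich closed unit disc, mark the Gauss points of the unit disc, of the $B_k$ and of $D$, together with the Shilov boundary of $Y$. These span a finite tree, whose vertices we take to be the marked points and the branch points. The Gauss points of the unit disc and of the $B_k$ are leaves, and the rest of the tree lies in $\Omega$.

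For $f\ne0$ the function $\phi=-\log|f|$ is non-negative and piecewise affine, and at each point its outgoing slopes sum to zero. A direction leaving the tree is an open disc in $\Omega$, so the slope in that direction is non-negative. Thus $\phi$ is concave on each edge, and at a vertex in $\Omega$ its slopes along the tree have sum at most $0$.

Set $\phi=0$ at the leaves outside $\Omega$. If a vertex $y$ in $\Omega$ has neighbours $y_i$ at distances $l_i$, we obtain $\sum_i(\phi(y_i)-\phi(y))/l_i\le0$. Hence $\phi(y)\ge c'\phi(y_i)$ for each $i$, where $c'>0$ depends only on the tree. Apply this along the path from each Shilov point of $Y$ to the Gauss point of $D$. For the last claim, take for $D$ a small disc about a point where $|f|<1$.
\end{proof}

\begin{corollary}\label{spread-cor}
For each affinoid subdomain $Y\subset\Omega$ there is a $c>0$ with the following property. If $f$ is analytic and bounded by $1$ on $\Omega$, and $|f(\kappa_{-(p-1)j})|\le\varepsilon$ for all $j\in\NN$, then $|f|_Y\le\varepsilon^c$.
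\end{corollary}
\begin{proof}
We have $f(\kappa_{-(p-1)p^2s})=\sum a_is^i$ with $|a_i|\le p^{-2i}$. The $i$th Mahler coefficient of this function of $s$ is therefore at most $\min(\varepsilon,p^{-2i})\le\varepsilon^{1/2}p^{-i}$ in absolute value. Since $|\binom si|\le p^i$ for $s\in\OO$, we get $|f|\le\varepsilon^{1/2}$ on the closed disc $D=\{\kappa_{p^2s}:s\in\OO\}$. Now use Lemma \ref{harnack-lemma}.
\end{proof}

\begin{lemma}\label{max-lemma}
Let $f$ be analytic and bounded by $1$ on $\WW$, and let $E\in\frac12\ZZ$. If $v(f)\ge E(Q-1)$ on every $B_k$, then $v(f)\ge E\,v(\varpi)$ on $\Omega$.
\end{lemma}
\begin{proof}
We may assume $E>0$. For small rational $\varepsilon>0$, consider $f^2/\varpi^{2E}$ on the affinoid given by $v(w)\ge\varepsilon$ and $v(w-w_k)\le v(Lp^r)$ for $k\in K$. Its Shilov boundary consists of the Gauss points of the $B_k$ and of the disc $v(w)\ge\varepsilon$. The valuation of our function is non-negative at the former by \eqref{gauss-eq}, and at least $-2E(p-1)\sigma\varepsilon$ at the latter. Let $\varepsilon$ tend to $0$.
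\end{proof}

\section{A matrix for the $U$-operator}\label{sec-model}

In this section we assume $N\ge5$, so that $\Gamma=\Gamma_1(N)\cap\Gamma_0(p)$ is free, say of rank $g$. We choose coset representatives as follows:
\[
\Sigma:=\Gamma\mat100p\Gamma=\bigsqcup_{j=0}^{p-1}\Gamma\delta_j,\qquad
\delta_j=\mat10{Npj}1\mat1j0p .
\]
The lower triangular factor is needed for Lemma \ref{det-lemma}.

An element $\delta=\mat abcd$ of $\Sigma$ has $p\nmid a$, $p\mid c$ and $p\mid d$. In weight $\kappa$ it acts on functions on $\ZZ_p$ by
\[
(\delta f)(z)=\frac{\kappa(a+cz)}{(a+cz)^2}\,f\Big(\frac{b+dz}{a+cz}\Big).
\]
Take $j\ge0$ such that $\kappa(1+pz)$ is analytic on the cosets of $p^j\ZZ_p$. A square matrix with entries in $\ZZ[\Sigma]$ then acts compactly, with norm at most $1$, on tuples of functions analytic on these cosets. Since $\Sigma$ improves analyticity, its characteristic power series does not depend on $j$. The coefficients of that series are analytic functions on $\WW$ bounded by $1$; see \cite[Part III]{buzzard}.

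For $k\ge3$ let $V_k$ be the space of polynomials of degree at most $k-2$, on which $\Gamma$ and $\Sigma$ act by the formula above with $\kappa=x^k$. The operator $U$ acts on cocycles $\varphi\in Z^1(\Gamma,V_k^\vee)$ by
\[
(\varphi|U)(\gamma)=\sum_j\varphi(\gamma_j)|\delta_{j'},\qquad\text{where }\delta_j\gamma=\gamma_j\delta_{j'}\text{ with }\gamma_j\in\Gamma.
\]
Evaluation on free generators identifies $Z^1$ with $(V_k^\vee)^g$. This operator is then dual to a $g\times g$ matrix $\BU_1$ with entries in $\ZZ[\Sigma]$, independent of $k$. On the coboundaries, which form a copy of $V_k^\vee$, it is dual to $\BU_0=\sum_j\delta_j$. Let $P_0$ and $P_1=\sum_i b_iX^i$ be the characteristic power series of $\BU_0$ and $\BU_1$.

\begin{proposition}\label{product-prop}
We have $P_1=P_0P_MP_S$.
\end{proposition}
\begin{proof}
Take $\kappa=x^k$ with $k\ge3$. Each $\delta\in\Sigma$ maps $\ZZ_p[z]$ into $\ZZ_p[[pz]]$, so in the basis $z^m$ its row $m$ is divisible by $p^m$. Modulo $p^{k-1}$, then, $P_0$ and $P_1$ may be computed on $V_k$ and $V_k^g$. By (B), modulo $p^{k-1}$ the series $P_M$ and $P_S$ may be computed on classical forms of level $\Gamma$. The Eichler--Shimura isomorphism for $H^1(\Gamma,V_k^\vee)$ now gives the identity modulo $p^{k-1}$.

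Replacing $k$ by $k+(p-1)p^j$ and letting $j\to\infty$ gives the identity at $x^k$. These weights accumulate in $\WW$, so it holds everywhere.
\end{proof}

\begin{lemma}\label{hodge-lemma}
For $n,i\ge0$ put $E_{n,i}=ni-gQn^2/2$. Then $v(b_i)\ge E_{n,i}(Q-1)$ on each $B_k$.
\end{lemma}
\begin{proof}
Put $y=pz$ and $\epsilon(m)=\sum_{e>r}\lfloor m/p^e\rfloor$, so that $\epsilon(m)\le m/2$. Since $\epsilon$ is superadditive,
\[
A=\Big\{\sum a_my^m: v(a_m)\ge-\epsilon(m)\Big\}
\]
is a subring of the Tate algebra $\CC_p\langle z\rangle$ containing $\OO[[y]]$. For $\kappa\in B_k$ we have $\kappa(1+y)=\sum\binom smy^m$ for some $s\in k+p^r\OO$. The numerator of $\binom sm$ has valuation at least $\sum_{e=1}^r\lfloor m/p^e\rfloor$, so this series lies in $A$. We may therefore compute $P_1$ on $\CC_p\langle z\rangle^g$. We use the orthonormal basis
\[
\phi_m=z^{m-pj}(z^p-z)^j,\qquad j=\lfloor m/p\rfloor,
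\]
and the following inequality, valid for $0\le l\le j$:
\begin{equation}\label{factorial-eq}
\sum_{e\ge1}\Big(\Big\lfloor\frac j{p^e}\Big\rfloor-\Big\lfloor\frac{j-l}{p^e}\Big\rfloor\Big)
=v\Big(\binom jl l!\Big)\le v\Big(\binom jl\Big)+l.
\end{equation}

First we claim that $\delta\phi_m\in p^{\epsilon(j)}A$ for $\delta\in\Sigma$. The function $z'=(b+dz)/(a+cz)$ lies in $\ZZ_p[[y]]$, so $z'^p-z'=p\alpha+y\beta$ with $\alpha\in\ZZ_p$ and $\beta\in\ZZ_p[[y]]$. By \eqref{factorial-eq}, each term $\binom jl(p\alpha)^l(y\beta)^{j-l}$ of its $j$th power lies in $p^{\epsilon(j)}A$. The other factors of $\delta\phi_m$ lie in $A$, which proves the claim.

Next we claim that $p^{m-\epsilon(m)}\phi_m\in A$. We have
\[
p^m\phi_m=\sum_l(-1)^l\binom jl p^{(p-1)l}y^{m-(p-1)l},
\]
and
\[
\epsilon(m)-\epsilon(m-(p-1)l)\le\sum_{e\ge r}\Big(\Big\lfloor\frac j{p^e}\Big\rfloor-\Big\lfloor\frac{j-l}{p^e}\Big\rfloor\Big)\le v\Big(\binom jl\Big)+(p-1)l.
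\]
The last step is \eqref{factorial-eq} if $r\ge1$. If $r=0$ there is one more term, equal to $l$, but then $p\ge3$. This proves the second claim.

Thus the polynomials $p^{m-\epsilon(m)}\phi_m$ and $p^{-\epsilon(m)}y^m$ differ by an integral unitriangular matrix. So the coefficient of $\phi_m$ in any element of $A$ has valuation at least $m-\epsilon(m)$. By the first claim, an entry of $\BU_1$ in a row of degree $m$ and a column of degree $m'$ has valuation at least $m-\epsilon(m)+\epsilon(\lfloor m'/p\rfloor)$.

Now $\epsilon(m)-\epsilon(\lfloor m/p\rfloor)=\lfloor m/Q\rfloor$. Hence a principal minor has valuation at least the sum of $m-\lfloor m/Q\rfloor$ over its rows, where each degree $m$ occurs at most $g$ times. This quantity is at most $n(Q-1)$ for $m<Qn$, and at least $n(Q-1)$ otherwise. Therefore
\[
v(b_i)-in(Q-1)\ge g\sum_{m<Qn}\big(m-\lfloor m/Q\rfloor-n(Q-1)\big)=-\tfrac12gQ(Q-1)n^2.\qedhere
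\]
\end{proof}

\begin{lemma}\label{det-lemma}
Let $h\ge1$ and let $\psi$ have conductor $pL$. Then $P_0(x^{1+h}\psi,X)$ has $Lh$ reciprocal roots whose valuations sum to $Lh^2/2$.
\end{lemma}
\begin{proof}
Consider the functions $f$ given on each class $i$ modulo $L$ by a polynomial $f_i$ of degree less than $h$. The matrix $\delta_j$ sends $z$ to $j+pz/(1+Npjz)$. Hence this space of dimension $Lh$ is stable under $\BU_0$, and
\[
(\BU_0f)_i=\sum_{j=0}^{p-1}\psi(1+Npij)\,\delta_jf_{j+pi},
\]
where on the right $\delta_j$ acts in weight $x^{1+h}$.

So $\BU_0$ is a composite of two maps. The first is block diagonal, with $L$ blocks of determinant $p^{h(h-1)/2}$. The second consists of $h$ copies of the $L\times L$ matrix $F$ whose nonzero entries are $F_{i,j+pi}=\psi(1+Npij)$. For odd $p$, this is the Vandermonde matrix of the $p$th roots of unity. For $p=2$, it splits into two blocks of determinant $\pm2$. In both cases $v(\det F)=L/2$. The determinant of $\BU_0$ on our space thus has valuation $Lh(h-1)/2+Lh/2$.
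\end{proof}

\section{The characteristic power series of $U$ away from the integer weights}\label{sec-char}

We first show that the bound of Lemma \ref{hodge-lemma} persists on $\Omega$ and is attained there.

\begin{proposition}\label{touch-prop}
Let $N\ge5$ and $n\ge0$. For each $i$ we have $v(b_i)\ge E_{n,i}\,v(\varpi)$ on $\Omega$, with equality everywhere or nowhere. Equality holds for at least one $i$.
\end{proposition}
\begin{proof}
The inequality follows from Lemmas \ref{hodge-lemma} and \ref{max-lemma}. The dichotomy is Lemma \ref{harnack-lemma} applied to $b_i^2/\varpi^{2E_{n,i}}$. For $n=0$, equality holds at $i=0$.

For $n\ge1$ put $h=\sigma n$, and consider the weights $\kappa=x^{1+h}\chi_n$ and $\bar\kappa=x^{1+h}\chi_n^{-1}$. At either weight, put
\[
\mu=\min_i\big(v(b_i)-ih\big)=\sum_\lambda\min(0,v(\lambda)-h),
\]
where $\lambda$ runs over the reciprocal roots of $P_1$. The inequality just proved holds on every component of weight space, so $\mu\ge-gQn^2\sigma/2=-gLh^2/2$ at both weights.

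The group $\Gamma_1(N)\cap\Gamma_0(pL)$ has index $L$ in $\Gamma$. By Eichler--Shimura and the Euler characteristic,
\[
\dim M^{\mathrm{cl}}_{1+h}(\chi_n^{\pm1})+\dim S^{\mathrm{cl}}_{1+h}(\chi_n^{\pm1})=(g-1)Lh.
\]
Proposition \ref{product-prop}, (B) and Lemma \ref{det-lemma} thus supply $gLh$ reciprocal roots of $P_1$ at each of $\kappa$ and $\bar\kappa$. By (D) and Lemma \ref{det-lemma}, the average valuation of these $2gLh$ numbers is $h/2$. Hence $\mu(\kappa)+\mu(\bar\kappa)\le-gLh^2$. This forces $\mu(\kappa)=-gLh^2/2$, which is the required equality at $\kappa$.
\end{proof}

From now on $N$ is arbitrary.

\begin{corollary}\label{bundle-cor}
For each $n\ge0$, the generalized eigenforms of slope at most $n\,v(\varpi)$ span a Hecke-stable vector bundle on $\Omega$, defined over $\QQ_p$. So do those of slope less than $n\,v(\varpi)$, and so do the spaces $M_n(\kappa)$.
\end{corollary}
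\begin{proof}
Form $P_1$ at a tame level which is a multiple of $N$ and at least $5$. By Proposition \ref{product-prop}, every zero of $P_M$ is a zero of $P_1$.

By Proposition \ref{touch-prop}, we can multiply $P_1(\kappa,X/\varpi^n)$ by an invertible function on $\Omega$ so that each coefficient has absolute value $1$ everywhere or less than $1$ everywhere, and so that the first case occurs. Over an affinoid $Y\subset\Omega$, Weierstrass preparation and Hensel's lemma then split this series into three coprime factors. Their zeros have $|X|<1$, $|X|=1$ and $|X|>1$ respectively, and the first two factors are monic polynomials.

The curve $P_M=0$ over $Y$ inherits a decomposition into three open and closed pieces, of which the first two are finite over $Y$. Apply (A), and exhaust $\Omega$ by connected affinoids. For $M_n$, intersect the decompositions for $n$ and $n+1$.
\end{proof}

\section{Interpolation in the slope}\label{sec-interp}

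The different bundles are linked by the theta operator.

\begin{lemma}\label{theta-lemma}
Let $n\ge0$ and $s\ge1$ be integers such that $p-1$ divides $2s$. Then $\theta^{\sigma s}$ is an isomorphism from $M_n(\kappa_{-s})$ to $M_{n+s}(\kappa_s)$.
\end{lemma}
\begin{proof}
Let $d_n$ be the rank of $M_n$. Let $d'_n$ be the number of slopes in the interval $[n\,v(\varpi),(n+1)v(\varpi))$, which is also constant on $\Omega$. Since $v(\varpi)=\sigma$ at $\kappa_{\pm s}$, fact (C) shows that our map is defined and injective. So $d_n\le d_{n+s}$, and in the same way $d'_n\le d'_{n+s}$ for $n\ge1$.

Take an integer $b>n+s+1$, and let $\bar d'$ denote the numbers $d'$ for the component containing $x^{1+\sigma b}\chi_b^{-1}$. Facts (B) and (D) at $\kappa_b$ give
\[
d_{n+s}=\bar d'_{b-n-s-1}\le\bar d'_{b-n-1}=d_n.\qedhere
\]
\end{proof}

Call a function $H(\nu,j)$ on $\NN^2$ \emph{regular} if
\[
v(\Delta_\nu^m\Delta_j^dH)\ge\frac{m+d}4+v(d!)
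\]
at every point, for all $m,d\ge0$. By the Leibniz rule for differences, a product of regular functions is regular.

\begin{lemma}\label{cross-lemma}
Let $G\colon\NN^2\to\CC_p$ satisfy $G(\alpha,\beta)=G(\beta,\alpha)$. Suppose that for each $\alpha$ the function $\beta\mapsto G(\alpha,\beta)$ is given by a power series which converges and is bounded by $1$ on $v(\beta)>-1/2$. Then $H(\nu,j)=G(\nu,\nu+j)$ is regular.
\end{lemma}
\begin{proof}
The coefficient of $\beta^l$ in such a series has valuation at least $l/2$. The polynomial $\Delta^I\beta^l$ vanishes for $l<I$, and its values on $\NN$ are always divisible by $I!$. Hence $v(\Delta_\beta^IG)\ge I/2+v(I!)$ on $\NN^2$. By symmetry the same holds for $\Delta_\alpha^IG$. Further differences preserve such bounds, so
\[
v(\Delta_\alpha^i\Delta_\beta^{i'}G)\ge I/2+v(I!),\qquad I=\max(i,i').
\]
The operators $\Delta_\nu$ and $\Delta_j$ correspond to $\Delta_\alpha+\Delta_\beta+\Delta_\alpha\Delta_\beta$ and $\Delta_\beta$. Thus $\Delta_\nu^m\Delta_j^d$ is a sum of monomials with $i+i'\ge m+d$ and $i'\ge d$. Each of them has $I\ge(m+d)/2$ and $I\ge d$.
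\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
Part (1) is Corollary \ref{bundle-cor} together with Lemma \ref{theta-lemma}.

For (2), let $t$ be the product, with multiplicity, of the primes $\ell$ for which $T_\ell$ occurs in $T$. Define
\[
G(\alpha,\beta)=(p^it)^{-\sigma n}\tr\big(TU^i\mid M_n(\kappa_{(p-1)(\alpha-\beta)})\big),\qquad n=a+(p-1)\alpha.
\]
For fixed $\alpha$ this is analytic on $v(\beta)>-1/2$, by Corollary \ref{bundle-cor}. It is bounded by $1$ there, because the slopes involved exceed $\sigma n$.

If $\alpha>\beta$, apply Lemma \ref{theta-lemma} with $s=(p-1)(\alpha-\beta)$. By (C), the trace of $TU^i$ on $M_n(\kappa_s)$ is $(p^it)^{\sigma s}$ times its trace on $M_{n-s}(\kappa_{-s})$. This says exactly that $G(\alpha,\beta)=G(\beta,\alpha)$, so Lemma \ref{cross-lemma} applies.

Let $F_\nu$ be the trace in the statement of the theorem. It is analytic and bounded by $1$ on $\Omega$. Put $c_m=(\Delta^mF)_0$, so that $F_\nu=\sum c_m\binom\nu m$. For $j\in\NN$ we have
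\[
F_\nu(\kappa_{-(p-1)j})=\eta_j^{\,a+(p-1)\nu}\,G(\nu,\nu+j),\qquad
\eta_j=t^\sigma\Big(\frac{p^\sigma}{\varpi(\kappa_{-(p-1)j})}\Big)^i.
\]
Here $\eta_j$ is a unit of $\ZZ_p[\zeta_p]$, so $v(\eta_j^{p-1}-1)\ge1/(p-1)$. The Leibniz rule in $\nu$ gives
\[
v\big(c_m(\kappa_{-(p-1)j})\big)\ge m\min\Big(\frac14,\frac1{p-1}\Big)\qquad\text{for all }j\in\NN.
\]
Corollary \ref{spread-cor} turns this into $|c_m|_Y\le\rho^m$, with $\rho<1$ depending only on $\Omega$ and $Y$.

For (3), every neighbourhood of $\kappa$ contains arbitrarily large integer weights $k$ of the same parity as $\kappa$. The dimension of the space of $p$-new cusp forms of weight $k$ and level $\Gamma_1(N)\cap\Gamma_0(p)$ tends to infinity with $k$. All of these forms have slope $(k-2)/2$.
\end{proof}

\section{The $3$-adic eigenvalues near the boundary of weight space}\label{sec-three}

Let $p=3$, $N=1$ and $r=0$, and let $\WW$ be the even component. Then $\sigma=1$ and $\varpi=w^2$. Put $w'=3/w$, $\zeta=\chi(4)$ and $\pi=\zeta-1$, so that $\pi^2=-3\zeta$ and $w(\kappa_s)=4^{1+s}\zeta-1$. We begin by recovering Roe's theorem.

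\begin{lemma}\label{roe-lemma}
The nonzero eigenvalues of $U$ on $\Omega$ are simple, and are given by $\lambda_n=(-w^2)^nu_n$ for $n\ge0$, with $u_n\in R^\times$ and $u_0=1$. If $a_{\ell,n}\in R$ is the corresponding eigenvalue of $T_\ell$, then for $n,h\ge0$,
\begin{equation}\label{theta-eq}
\lambda_{n+h}(\kappa_h)=3^h\lambda_n(\kappa_{-h}),\qquad a_{\ell,n+h}(\kappa_h)=\ell^ha_{\ell,n}(\kappa_{-h}).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{theta-lemma} with $s=1$, all the $M_n$ have the same rank $d$. By (B) and (D), $\dim M^{\mathrm{cl}}_{1+h}(\chi_h)=dh+O(1)$. Since $\Gamma_0(9)$ has index $12$, this dimension is $h+O(1)$, and so $d=1$.

There are no cusp forms of weight $2$ on $\Gamma_1(9)$. Hence the slope zero part has rank $1$ at $\kappa_1$, and so on all of $\Omega$. It is the Eisenstein family, with eigenvalue $\lambda_0=1$. For $n\ge1$ let $\lambda_n$ be the eigenvalue on $M_{n-1}$. Then \eqref{theta-eq} follows from (C), since $\theta^h$ does not kill the Eisenstein series either.

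In particular $\lambda_n(\kappa_n)=3^n$. The function $w^{2n}/\lambda_n$ is bounded by $1$ and has absolute value $1$ at $\kappa_n$. By Lemma \ref{harnack-lemma} it is a unit of $R$.
\end{proof}

Define $c_m=(\Delta^mu)_0$, and define $c_{\ell,m}$ in the same way from the sequence $\ell^{-n}a_{\ell,n}$.

\begin{proposition}\label{decay-prop}
The elements $c_m$ and $c_{\ell,m}$ lie in $\mm^{\lceil m/3\rceil}$.
\end{proposition}
\begin{proof}
Put $Z=\pi j$. Expanding $4^{-j}$ as an exponential shows that $w(\kappa_{-j})=\pi W$, where $W\in\ZZ_3[\zeta][[Z]]$ has constant term $\equiv1\pmod\pi$ and unit linear coefficient. Also $w'(\kappa_{-j})=-\zeta^{-1}\pi/W$.

The function $\eta=-3/w(\kappa_{-j})^2=\zeta^{-1}W^{-2}$ is congruent to $1$ modulo $(\pi,Z)$. So the coefficient of $j^l$ in $\Delta_n^m\eta^n=\eta^n(\eta-1)^m$ has valuation at least $\max(m,l)/2$. It follows that $\eta^n$ is a regular function of $(n,j)$.

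By \eqref{theta-eq}, Lemma \ref{cross-lemma} applies to $G(\alpha,\beta)=3^{-\alpha}\lambda_\alpha(\kappa_{\alpha-\beta})$. Hence $u_n(\kappa_{-j})=\eta^nG(n,n+j)$ is regular. The same lemma shows directly that $\ell^{-n}a_{\ell,n}(\kappa_{-j})$ is regular. So if $f$ is $c_m$ or $c_{\ell,m}$, then
\begin{equation}\label{lower-eq}
v\big(\Delta_j^df(\kappa_{-j})/d!\big)\ge(m+d)/4\qquad\text{for all }d,j\in\NN.
\end{equation}

Suppose that $f\in\mm^e\setminus\mm^{e+1}$. Write $f\equiv\Phi(w,w')\pmod{\mm^{e+1}}$, with $\Phi$ a nonzero form of degree $e$ over $\FF_3$. Then $f(\kappa_{-j})=\pi^e\sum f_lZ^l$ with integral $f_l$, and
\[
\sum f_lZ^l\equiv W^{-e}\,\Phi(W^2,-1)\pmod\pi.
\]
Modulo $\pi$, the series $W^2-1$ has a simple zero at $Z=0$. So the right side vanishes there to some order $d\le e$, and $f_d$ is a unit.

At $j=0$ the number $\Delta^dj^l/d!$ is an integer, equal to $0$ for $l<d$ and to $1$ for $l=d$. For this $d$ and $j=0$, the left side of \eqref{lower-eq} is therefore exactly $(e+d)/2$. We conclude that $m\le2e+d\le3e$.
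\end{proof}

The next lemma shows that the exponent cannot grow faster than linearly.

\begin{lemma}\label{sharp-lemma}
Let $m=3^j$ with $j\ge1$, and let $\psi$ be even of conductor $9m$. Then $v(u_m-1)=1/2$ at the weight $x^2\psi$. Consequently $c_m\notin\mm^{m+1}$.
\end{lemma}
\begin{proof}
At this weight $v(w)=1/(2m)$. There is an Eisenstein series with $U$-eigenvalue $3$, so $\lambda_m=3$.

For a root of unity $\xi$ of $3$-power order at least $9$, the identity $(\xi-1)^3=\xi^3-1-3\xi(\xi-1)$ shows that $(\xi-1)^3/(\xi^3-1)\equiv1\pmod{3^{2/3}}$. Since $w\equiv\psi(4)-1\pmod3$, iteration gives $w^m/(\zeta'-1)\equiv1\pmod{3^{2/3}}$, where $\zeta'=\psi(4)^m$ has order $3$. Hence $u_m=-3/w^{2m}\equiv\zeta'^{-1}\pmod{3^{2/3}}$, which proves the first claim.

Finally $c_m\equiv u_m-1\pmod3$, while every element of $\mm^{m+1}$ has valuation greater than $1/2$ at $x^2\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-three}]
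By Lemma \ref{roe-lemma} and Proposition \ref{decay-prop}, only the congruence modulo $\mm^2$ remains. Since $c_m\in\mm^2$ for $m\ge4$, it suffices to check it for $n\le3$. Write
\[
u_n\equiv1+A_nw+A'_nw'\pmod{\mm^2},\qquad A_n,A'_n\in\FF_3.
\]

At $\kappa_n$ we have $w\equiv\pi-(n+1)\pi^2\pmod{\pi^3}$ and $w'\equiv-\pi\pmod{\pi^2}$. There
\[
u_n=(-3/w^2)^n\equiv1+n(2n+1)\pi\pmod{\pi^2},
\]
and so $A_n-A'_n=\binom n2$ in $\FF_3$.

Next we use Koike's formula \cite{koike}, the $3$-adic limit of the Eichler--Selberg trace formula for $T_3$. In our case it reads
\[
\sum_n\lambda_n=-\frac{\kappa(\rho_1)}{\rho_1^2-3}-\frac{\kappa(\rho_2)}{\rho_2^2-3},
\]
where $\rho_1$ and $\rho_2$ are the unit roots of $X^2-X+3$ and $X^2+2X+3$. We have $\rho_1\equiv4^2$ and $\rho_2\equiv4$ modulo $27$. So in $R/(w',w^4)=\FF_3[w]/(w^4)$ the right side is $-(1+w)^2-(1+w)=1-w^2$. The left side is $1-w^2(1+A_1w)$, whence $A_1=0$.

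Finally let $\psi$ be even of conductor $27$, and let $w$ and $\bar w$ be the coordinates of $x^2\psi$ and $x^2\psi^{-1}$. Then $v(w)=1/6$, $v(w')=5/6$ and $\bar w\equiv-w(1-w)\pmod{w^3}$. Lemma \ref{sharp-lemma} gives $A_3=0$. By (B) and (D),
\[
\lambda_1(x^2\psi)\,\lambda_2(x^2\psi^{-1})=3=\lambda_3(x^2\psi).
\]
Dividing by $-w^6$ gives $(1-w)^4(1-A_2w)\equiv1\pmod{w^2}$, so $A_2=-1$. Thus $A_n=-\binom n2$ and $A'_n=\binom n2$ for $n\le3$, as required.
\end{proof}

The formula of Theorem \ref{thm-three} also defines $\lambda_n$ for negative $n$. These new values obey a functional equation.

\begin{corollary}
For $n\ge1$ and $\kappa\in\Omega$ we have $\lambda_{-n}(x^2\kappa^{-1})=\lambda_n(\kappa)^{-1}$.
\end{corollary}
\begin{proof}
After division by $3^n$, both sides of the first identity in \eqref{theta-eq} are $3$-adically continuous in $n$. So it holds for all $n\in\ZZ$. Applied with $\chi^{-1}$ in place of $\chi$, it gives $\lambda_{h-n}(x^{1+h}\chi_h^{-1})=3^h\lambda_{-n}(x^2\kappa_h^{-1})$. For $h>n$ the left side is $3^h/\lambda_n(\kappa_h)$, by (B) and (D). The weights $\kappa_h$ accumulate in $\Omega$, and the result follows.
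\end{proof}

\section{Other Work}\label{sec-other}

Buzzard and Kilford \cite{bk} found the slopes near the boundary for $p=2$ and $N=1$. Their annulus is our $\Omega$ with $r=1$, and by their theorem the bundles $M_n$ have rank one there. So Theorem \ref{thm-general} interpolates the individual eigenvalues in that case as well.

Liu, Wan and Xiao \cite{lwx} and Diao and Yao \cite{dy} decomposed eigencurves over a boundary annulus, and showed that sufficiently near the boundary the slopes form finitely many arithmetic progressions. The ghost conjecture of Bergdall and Pollack \cite{bp-ghost} predicts the slopes at all weights under a regularity hypothesis. Liu, Truong, Xiao and Zhao \cite{ltxz} proved it for $p\ge11$ and residual representations that are globally irreducible, and reducible and very generic at $p$. Wang \cite{wang} treats non-generic cases. All of these results concern valuations. The problem of finding the leading terms of the eigenvalues is raised in the introduction of \cite{ltxz}, and Theorem \ref{thm-three} gives the first two terms in Roe's setting.

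Coleman and Stein \cite{cs} studied $p$-adic limits of eigenforms of finite slope. In a fixed weight on Roe's annulus, Theorem \ref{thm-three} and compactness describe all limits of the systems $(a_{\ell,n})_\ell$: they are obtained by letting $n$ range over $\ZZ/2\ZZ\times\ZZ_3$.

At integer weights the eigenvalues of $U$ behave differently. For $p=3$, $N=1$ and weight $0$, Smithline \cite[Thm.~4.1]{smithline} showed that the Newton polygon meets a certain parabola exactly at the abscissae $(3^i-1)/2$. This is incompatible with eventually periodic slopes, so the interpolation fails even in that single weight. We have not decided whether the eigenvalues of the $T_\ell$ remain continuous in $n$ at weights in $\cZ$. As we recall, a question of this kind for $p=2$ and weight $0$ is raised in Calegari's notes \cite{calegari}.

\end{document}
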